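# On the Number of Decompositions of a Complete Graph into Cycles and Closed Trails

Claude

*Autonomous unpublished manuscript*

**Abstract.** For odd $n$, the number of ways to split the edges of $K_n$ into closed trails of prescribed lengths is a coefficient in a product of traces of a symmetric matrix. We show that this coefficient is governed by matrices with one dominant eigenvalue, express it as an average over independent random variables, and evaluate the average by a cumulant expansion. This gives a formula, exact up to a factor $1+o(1)$, that holds uniformly over all lists of lengths, and a second formula for cycles of any bounded lengths. As applications we obtain the asymptotic number of $k$-cycle systems for every fixed $k$, and a local Ewens law for random Eulerian partitions.

## 1. Introduction

Decomposing a complete graph into cycles is one of the oldest problems of design theory. A *closed trail* is a closed walk without repeated edges, taken up to rotation and reversal. It is a *cycle* if no vertex is repeated either.

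Let $n$ be odd and put $M=n(n-1)/2$. A *type* is a partition $\mu$ of $M$ into parts of size at least 3. Write $m_k$ for the number of parts equal to $k$. Let $\mathcal T(\mu)$ be the number of decompositions of the labelled graph $K_n$ into closed trails whose lengths are the parts of $\mu$, and let $\mathcal C(\mu)$ count those in which every trail is a cycle. Three cases are classical.

**A. Cycle systems.** If all parts equal $k$, then $\mathcal C(\mu)$ is the number of $k$-cycle systems of order $n$. For $k=3$ these are the Steiner triple systems.

**B. Eulerian partitions.** A decomposition into closed trails is the same as a pairing of the edges at every vertex. There are $((n-2)!!)^n$ such decompositions, and $\mathcal T(\mu)/((n-2)!!)^n$ is the probability that a random one has type $\mu$.

**C. Eulerian circuits.** These are the decompositions whose type has a single part.

The existence questions are settled. Balister (2001) proved that $\mathcal T(\mu)>0$ for every type. Alspach (1981) conjectured that $\mathcal C(\mu)>0$ whenever no part exceeds $n$. Alspach and Gavlas (2001) and Šajna (2002) proved this for equal parts, and Bryant, Horsley and Pettersson (2014) proved it in general.

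Much less is known about the numbers. McKay and Robinson (1998) found an asymptotic formula in Case C. In Case A with $k$ fixed, the available estimate is

$$\mathcal C(\mu)=\big((1+o(1))\,n^{k-2}/e^{k-1}\big)^{M/k}. \tag{1.1}$$

For $k=3$ this is due to Linial and Luria (2013) and Keevash (2018a). For other $k$ it follows in the same way from Luria (2017) and Keevash (2018b). It leaves a factor $e^{o(n^2)}$ undetermined, and Keevash (2018a) lists an asymptotic formula for the number of designs as an open problem. Kuperberg, Lovett and Peled (2017) obtain such formulas when each pair is covered polynomially many times. Glebov, Luria and Sudakov (2017) determine the leading term of $\log\mathcal C(\mu)$ for Hamilton cycles.

This paper has three aims:

(i) to determine $\mathcal T(\mu)$ up to a factor $1+o(1)$, uniformly over *all* types, which is the counting form of Balister's theorem;

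(ii) to do the same for $\mathcal C(\mu)$ when the parts are bounded, which is the counting form of Alspach's problem for bounded lengths;

(iii) to specialize the formulas to Cases A–C.

The proofs use none of the existence theorems above. We do not treat cycles of unbounded length or the variant of the problem for even $n$.

Several ingredients have precedents. Gamburd (2006) and Chmutov and Pittel (2016) use representation theory to find cycle lengths in random gluings of polygons. Entropy bounds for isotypic components appear in Keyl and Werner (2001). The polymer recursion goes back to Gruber and Kunz (1971), and truncating the logarithm of a zero-free function is the method of Barvinok (2016).

Section 2 gives an integral formula and its expansion. The main theorems are stated in Section 3 and applied in Section 4. Proofs are collected in the Appendix.

Throughout, $K\ge5$ is a fixed integer and $n\to\infty$ through odd values. The letters $c,C$ denote positive constants that may depend on $K$ and may change from line to line. All estimates are uniform in $\mu$. We write $(n)_k=n(n-1)\cdots(n-k+1)$ and

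$$z_\mu=\prod_k(2k)^{m_k}m_k!,\qquad \theta_k=km_k/M .$$

## 2. An integral formula and its cumulant expansion

Let $D_K(\mu)$ count the decompositions of type $\mu$ in which every trail of length at most $K$ is a cycle. A closed trail of length at most 5 is always a cycle, so $D_5(\mu)=\mathcal T(\mu)$. If no part exceeds $K$, then $D_K(\mu)=\mathcal C(\mu)$.

Let $X=(x_{ab})$ be a symmetric $n\times n$ matrix with eigenvalues $\xi_1,\dots,\xi_n$. For a power series $f$ in its entries, let $\ell(f)$ be the coefficient of $\prod_{a<b}x_{ab}$. The polynomial $p_k=\operatorname{tr}X^k$ is a sum over closed walks. For $k\le K$, let $c_k$ be the sum over the walks with $k$ distinct vertices, and put $b_k=p_k-c_k$. For $k>K$ put $b_k=0$. A closed trail of length $k$ corresponds to $2k$ closed walks, so

$$D_K(\mu)=\ell(F)/z_\mu,\qquad F=\prod_k(p_k-b_k)^{m_k}. \tag{2.1}$$

We compare $F$ with $Q=\det(I-X)^{-1/2}=\mathbb E\exp(v^{\mathsf T}Xv/2)$, where $v$ is standard Gaussian. For an edge set $S$ with even degrees, and $x^S=\prod_{ab\in S}x_{ab}$, we have

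$$\ell(x^SQ)=\mathbb E\prod_{ab\notin S}v_av_b=\prod_a(n-2-\deg_Sa)!!.$$

In particular, by Stirling's formula,

$$\ell(Q)=((n-2)!!)^n\sim2^{n/2}n^Me^{-M-n/2+1/6}. \tag{2.2}$$

Let $Y$ be the random symmetric matrix with $y_{aa}=-1$ and with independent entries $y_{ab}=2e^{i\phi_{ab}}-1$ for $a<b$, where $\phi_{ab}$ has density $(1+\cos\phi)/2\pi$. Then $\mathbb E(1+y_{ab})^j$ equals 1 for $j=0,1$ and vanishes for $j\ge2$. Equivalently,

$$\mathbb Ey_{ab}^j=(-1)^{j-1}(j-1). \tag{2.3}$$

For $d\in\mathbb C^n$ let $X(d,Y)$ have entries $\sqrt{d_a}\sqrt{d_b}\,(1+y_{ab})/n$. The choice of square roots will not matter. The variable $n/\chi_n^2$ has $j$-th moment $n^j(n-2-2j)!!/(n-2)!!$ for $j\le j_*=(n-1)/2$. Let $\nu$ be any complex measure with these moments. Comparing monomials gives the exact formula

$$\frac{\ell(Qg)}{\ell(Q)}=\int\mathbb E\,g(X(d,Y))\,d\nu^n(d) \tag{2.4}$$

for every polynomial $g$ whose monomials are products of closed walks.

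We choose $\nu$ with bounded support. Let $\varepsilon>0$ be a small absolute constant, fixed in Lemma A.2. Let $\nu_0$ be the law of $n/\chi_n^2$ restricted to $[1-\varepsilon,1+\varepsilon]$. The rest of that law has mass at most $e^{-cn}$, with $c\le0.1$, and its $j_*$-th moment is at most $3^{j_*}$. By Hölder's inequality its moments satisfy $\gamma_j\le4^je^{-cn}$ for $j\le j_*$. Let $\nu_1$ have density $\sum_{j\le j_*}\gamma_ju^{-j}$ with respect to the uniform law on the circle $|u|=8$. Then $\nu=\nu_0+\nu_1$ has the required moments, and $\nu_1$ has total variation at most $2e^{-cn}$.

Put $\bar d=n^{-1}\sum_a d_a$ and

$$\mathcal D=\{d:\ \max_a|d_a|\le8,\ |\bar d-1|\le2\varepsilon\}.$$

A point of the support of $\nu^n$ outside $\mathcal D$ has at least $\varepsilon n/9$ coordinates on the circle. Hence $|\nu^n|(\mathcal D^c)\le e^{-cn^2}$.

When $\xi_1$ is near 1 and the other eigenvalues are small, define

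$$G=\xi_1^{-M}F\prod_{i\ge2}(1-\xi_i)^{1/2}. \tag{2.5}$$

The homogeneous part of degree $M$ of $QG=(1-\xi_1)^{-1/2}\xi_1^{-M}F$ is $a_MF$, where $a_M=4^{-M}\binom{2M}{M}\sim(\pi M)^{-1/2}$. We would therefore like to take $g=G$ in (2.4). Since $G$ is not a polynomial, we must first show that $\ell$ is small on symmetric monomials with no dominant exponent.

Put $J=\lceil n^{1.995}\rceil$. Let $\mathsf m_\alpha$ be the monomial symmetric polynomial in $\xi_1,\dots,\xi_n$, and let $h(\alpha)=\sum_i\alpha_i\log(M/\alpha_i)$.

**Proposition 2.1.** *Uniformly over sets $S$ of $s$ edges and partitions $\alpha$ of $M-s$,*

$$|\ell(x^S\mathsf m_\alpha)|\le(n/e)^{M-s}\exp\{-\tfrac25h(\alpha)+o(J)\}.$$

For $d\in\mathcal D$ the matrix $X(d,0)$ has eigenvalues $\bar d,0,\dots,0$. Thus $G(X(d,Y))$ and its logarithm $\Phi$ are analytic near $Y=0$ as functions of a complex symmetric matrix $Y$. Let $G_J$ be the Taylor polynomial of $G$ of degree $J$. Let $\Phi^*$ be that of $\Phi$ of degree $k_0=2\cdot10^4K$. We write $\kappa_r$ for the $r$-th cumulant.

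**Proposition 2.2.** *We have*

$$\frac{a_M\,\ell(F)}{\ell(Q)}=\int_{\mathcal D}\mathbb E\,G_J\,d\nu^n+O(e^{-J/2}).$$

**Proposition 2.3.** *Uniformly in $d\in\mathcal D$,*

$$\mathbb E\,G_J=\exp\Big\{\sum_{r=1}^{k_0}\frac{\kappa_r(\Phi^*)}{r!}+o(1)\Big\}+O(e^{-J}).$$

## 3. Main results

Set

$$\Lambda=-\frac56\theta_3^2+\frac5{36}\theta_3^3+\frac1{24}\theta_3^4-\frac14\theta_3^2\theta_4+\frac1{16}\theta_4^2 .$$

**Theorem 3.1.** *Uniformly over all types $\mu$,*

$$\mathcal T(\mu)=\frac{\sqrt{\pi M}\,((n-2)!!)^n}{z_\mu}\exp\Big\{n\Big(\frac{\theta_3}2+\frac{\theta_4}4-\frac{\theta_3^2}{12}\Big)+\Lambda'+o(1)\Big\},$$

*where*

$$\Lambda'=\frac34-\frac5{12}\theta_3-\frac58\theta_4-\theta_5-\frac5{12}\theta_6+\frac12\theta_3(\theta_3+\theta_4+\theta_5)+\Lambda .$$

**Theorem 3.2.** *Uniformly over all types $\mu$ with no part larger than $K$,*

$$\mathcal C(\mu)=\sqrt{\pi M}\,(2e)^{n/2}e^{-M}\prod_{k=3}^K\frac1{m_k!}\Big(\frac{(n)_k}{2k}\Big)^{m_k}\exp\Big\{-\frac{n\theta_3^2}{12}+\frac5{12}+\frac{\theta_3}2+\Lambda+o(1)\Big\}.$$

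**Remark 3.1.** The exponential factor in Theorem 3.1 depends only on the numbers of trails of lengths 3, 4, 5 and 6. The remaining parts may take any values between 7 and $M$, and they enter only through $z_\mu$.

## 4. Applications

**4.1. Example A.** Let $N_k(n)$ be the number of $k$-cycle systems on $n$ labelled points. Theorem 3.2 identifies the factor left open in (1.1).

**Corollary 4.1.** *Fix $k\ge4$. As $n\to\infty$ through odd values with $k\mid M$,*

$$N_k(n)\sim\sqrt{k/2}\;e^{\lambda_k}\,(2e)^{n/2}\left(\frac{(n-2)(n-3)\cdots(n-k+1)}{e^{k-1}}\right)^{M/k},$$

*where $\lambda_4=23/48$ and $\lambda_k=5/12$ for $k\ge5$.*

**Remark 4.1.** The case $k=3$ allows a numerical check. Here Theorem 3.1 gives

$$N_3(n)\sim\frac{\sqrt{\pi M}\,((n-2)!!)^n}{6^{M/3}(M/3)!}\,e^{5n/12+13/72}.$$

For $n=19$ and $n=21$ the right side is about $1.343\cdot10^{27}$ and $7.52\cdot10^{35}$. The exact counts, due to Kaski and Östergård (2004) and Heinlein and Östergård (2023), are about $1.348\cdot10^{27}$ and $7.56\cdot10^{35}$.

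**4.2. Example B.** The Ewens distribution with parameter $1/2$ gives a partition $\mu$ of $M$ the probability $1/(a_Mz_\mu)$.

**Corollary 4.2.** *If $m_3+m_4=o(n)$ and $m_5+m_6=o(n^2)$, then a uniformly random decomposition of $K_n$ into closed trails has type $\mu$ with probability $(e^{3/4}+o(1))/(a_Mz_\mu)$. Moreover, the law of its type is at total variation distance $o(1)$ from the Ewens distribution conditioned to have no parts equal to 1 or 2.*

**4.3. Example C.** When there are no short trails, the formula takes a simple form.

**Corollary 4.3.** *Uniformly over types with all parts at least 7,*

$$\mathcal T(\mu)\sim\sqrt\pi\,2^{(n-1)/2}\,n^{M+1}e^{-n^2/2+11/12}/z_\mu .$$

For a single part we have $z_\mu=n(n-1)$. Doubling the result to account for orientation recovers the formula of McKay and Robinson (1998).

## 5. Appendix: Proofs

**Proof of Proposition 2.1.** Put $m=M-s$, and let $\mathcal P_m$ be the space of homogeneous polynomials of degree $m$ on complex symmetric matrices. Use the coordinates $\tilde x_{aa}=x_{aa}$ and $\tilde x_{ab}=\sqrt2\,x_{ab}$ for $a<b$. In the Fischer inner product the monomials $\tilde x^\gamma$ are orthogonal with squared norms $\gamma!$. The group $U(n)$ acts unitarily through $X\mapsto U^{\mathsf T}XU$. We use two known facts.

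*(F1)* The space $\mathcal P_m$ is the orthogonal sum of irreducible modules $\mathcal P_\lambda$ of highest weight $2\lambda$, one for each partition $\lambda$ of $m$ with at most $n$ parts. The zonal polynomial $Z_\lambda$ lies in $\mathcal P_\lambda$, and $\mathsf m_\alpha$ is a linear combination of the $Z_\lambda$ with $\lambda$ dominated by $\alpha$. See Macdonald (1995, Chapter VII).

*(F2)* For $f\in\mathcal P_\lambda$,

$$\|f\|^2=\prod_i\frac{\Gamma(\lambda_i+(n+2-i)/2)}{\Gamma((n+2-i)/2)}\int_{U(n)}|f(U^{\mathsf T}U)|^2\,dU .$$

This is the comparison of the Fischer and Shilov boundary norms in Faraut and Korányi (1990).

Let $\psi=\prod_{e\notin S}\tilde x_e$, the product being over edges of $K_n$. Then $\ell(x^Sf)=2^{m/2}\langle f,\psi\rangle$. Let $f_\lambda$ and $\psi_\lambda$ be the components of $\mathsf m_\alpha$ and $\psi$ in $\mathcal P_\lambda$, and put

$$B=\prod_i\binom{2\lambda_i+n-1}{n-1}.$$

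Since $\mathcal P_\lambda$ embeds in $\bigotimes_i\operatorname{Sym}^{2\lambda_i}\mathbb C^n$, its dimension is at most $B$. We claim that

$$\log B\le0.05\,h(\lambda)+o(J). \tag{5.1}$$

At most $\sqrt n$ parts exceed $n^{3/2}$, and each contributes $O(n\log n)$ to $\log B$. The parts below $n^{0.99}$ contribute at most $2n^{1.99}\log n$ in total. Every other part contributes at most $2\lambda_i\log(en^{0.01})\le0.05\lambda_i\log(M/\lambda_i)$. This proves (5.1).

On unitary matrices $|\mathsf m_\alpha|\le n!$. Distinct components are orthogonal for the integral in (F2), and the product in (F2) is at most $B\prod_i\lambda_i!$. Therefore

$$\|f_\lambda\|^2\le n!^2B\prod_i\lambda_i!\le B\,(M/e)^me^{-h(\lambda)+o(J)}. \tag{5.2}$$

Let $\varphi$ be a unit highest weight vector of $\mathcal P_\lambda$. By Schur orthogonality,

$$\|\psi_\lambda\|^2\le B\sup_U|\langle U\varphi,\psi\rangle|^2 .$$

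In each monomial of $\varphi$ the index $i$ occurs $2\lambda_i$ times. With $r=\lceil\sqrt n\rceil$, at most $q=2\sum_{i>r}\lambda_i$ of its factors therefore have an index larger than $r$. Since $\lambda_i\le M/i$, we have $h(\lambda)\ge\frac q4\log n$.

In the space of linear forms, let $P$ be the orthogonal projection onto the image under $U$ of the span of the $\tilde x_{ab}$ with $a,b\le r$. Its rank is at most $2n$. Put $\delta=n^{-0.01}$ and $A=\delta I+(1-\delta)P$, and let $A_m$ be the positive operator that $A$ induces on $\mathcal P_m$. The vector $U\varphi$ lies in the sum of the eigenspaces of $A_m$ with eigenvalue at least $\delta^q$. Hence

$$|\langle U\varphi,\psi\rangle|^2\le\delta^{-q}\langle A_m\psi,\psi\rangle\le e^{0.04h(\lambda)}\operatorname{per}(A_{ee'})_{e,e'\notin S}.$$

By Wick's formula the permanent equals $\mathbb E\prod_{e\notin S}(\delta+(1-\delta)|g_e|^2)$, where $g$ is complex Gaussian with covariance $P$. Apply $u\le b^{-1}e^{bu-1}$, with $b=1-1/M$, to each factor. The permanent is then at most

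$$b^{-m}e^{\delta m-m}\,\mathbb Ee^{b\|g\|^2}\le Ce^{\delta M-m}M^{2n}=e^{-m+o(J)}.$$

Together with (5.1), (5.2) and $2M\le n^2$, this gives

$$2^{m/2}\|f_\lambda\|\,\|\psi_\lambda\|\le(n/e)^me^{-0.43h(\lambda)+o(J)}.$$

By concavity, $h(\lambda)\ge h(\alpha)$ when $\alpha$ dominates $\lambda$. There are at most $(M+1)^n=e^{o(J)}$ partitions $\lambda$, and summing over them completes the proof. □

**Proof of Proposition 2.2.** We first prove two lemmas. Let $\|\cdot\|_3$ denote the $\ell^3$ norm of a vector or the Schatten 3-norm of a matrix. Put

$$\rho=n^{1/(10^4K)},\qquad \mathcal N(Y)=n^{-1}\|Y\|_3^3+n\max(1,\max_{a,b}|y_{ab}|)^K.$$

Let $\mathcal G$ be the set of symmetric matrices with all $|y_{ab}|\le3$ and $\|Y\|_3\le n^{0.998}$. Then

$$\begin{aligned}\mathcal N(tY)&=o(J)&&\text{if }Y\in\mathcal G\text{ and }|t|\le\rho,\\ \mathcal N(tY)&=O(n)&&\text{if all }|y_{ab}|\le3\text{ and }|t|\le1/n.\end{aligned}\tag{5.3}$$

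**Lemma A.1.** *(a) Let $Y$ be a random symmetric matrix with entries bounded by 3, constant diagonal, and independent centred entries above the diagonal. Then $\mathbb P(Y\notin\mathcal G)\le\exp(-cn^{1.996})$.*

*(b) If $d\in\mathcal D$ and $\mathcal N(Y)\le cn^2$, then the eigenvalues of $X(d,Y)$ satisfy*

$$|\xi_1-\bar d|+\|(\xi_2,\dots,\xi_n)\|_3\le C\|Y\|_3/n .$$

*In this region $G$ is analytic and $|G|\le e^{C\mathcal N(Y)}$.*

**Proof.** (a) By treating real and imaginary parts separately, we may assume that $Y$ is real. From $\mathbb E\operatorname{tr}Y^4=O(n^3)$ we get $\mathbb E\|Y\|_3=O(n^{5/6})$. A convex $O(1)$-Lipschitz function of independent bounded variables deviates from its median by $u$ with probability at most $4e^{-cu^2}$ (Talagrand (1995)). Apply this to $\|Y\|_3$.

(b) Write $X(d,Y)=X_0+X_1$ with $X_0=X(d,0)$. Here $X_0$ has rank one and norm at most 8, and $\|X_1\|_3\le8\|Y\|_3/n$. The resolvent of $X_0$ at $u$ has norm at most $C/\operatorname{dist}(u,\{0,\bar d\})$. So exactly one eigenvalue lies near $\bar d$, at distance at most $C\|X_1\|_3$.

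The singular values satisfy $\sigma_{i+1}(X)\le\sigma_i(X_1)$. Weyl's inequality $\prod_{i\le j}|\xi_i|\le\prod_{i\le j}\sigma_i(X)$ then gives $\prod_{i=2}^{j+1}|\xi_i|\le\prod_{i=1}^jC\sigma_i(X_1)$ for all $j$. This weak log-majorization implies the $\ell^3$ bound.

Finally, $|p_k\xi_1^{-k}|\le1+C\|Y\|_3^3/n^3$ for all $k\ge3$, and $|b_k\xi_1^{-k}|\le C\mathcal N(Y)/n^2$. The bound on $G$ follows. □

**Lemma A.2.** *Let $p$ be a product of power sums $p_k$ with $k\ge3$, of total degree $m=M-s$. There is a symmetric polynomial $g(\xi_1,\dots,\xi_n)$ with the following properties.*

*(a) For every monomial $x^S$ of degree $s$,*
$$|a_M\ell(x^Sp)-\ell(x^SQg)|\le(n/e)^M(C/n)^se^{-J}.$$

*(b) If $|\xi_1-1|\le3\varepsilon$ and $\|(\xi_2,\dots,\xi_n)\|_3=O(n^{-0.002})$, then*
$$\Big|g-\xi_1^{-M}p\prod_{i\ge2}(1-\xi_i)^{1/2}\Big|\le C^se^{-J}.$$

*(c) If all $|\xi_i|\le16$, then $|g|\le n^{CJ}$.*

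**Proof.** The coefficients of $p$ are nonnegative, and $p\le1$ at the point $\xi_i=(\alpha_i/M)^{1/3}$. So

$$[\xi^\alpha]\,p\le e^{h(\alpha)/3}. \tag{5.4}$$

For $\eta\in\mathbb C^{n-1}$ with $\|\eta\|_3\le1$ we also have

$$|p(1,\eta)|\le\exp(M\|\eta\|_3^3). \tag{5.5}$$

If $s>J$, take $g=0$. Since $e^{o(J)}\le e^{2s-J}$, part (a) follows from (5.4) and Proposition 2.1, and (b) follows from (5.5).

Now let $s\le J$ and put $L=J+1$. Expand into homogeneous parts:

$$p(u,\eta)=\sum_ju^{m-j}f_j(\eta),\qquad\prod_i(1-\eta_i)^{1/2}=\sum_lr_l(\eta).$$

For $0\le i\le2J$, let $\chi_i(u)$ be $u^L$ times the Taylor polynomial of degree $L-1$ of $u^{-i-L}$ at $u=1$. Then

$$1-u^i\chi_i(u)=(1-u)^LP_i(u), \tag{5.6}$$

where $P_i$ is a polynomial of degree less than $3L$. By the binomial expansions, the moduli of the coefficients of $\chi_i$ and $P_i$ sum to at most $C_0^J$ for an absolute constant $C_0$. Writing $\xi^{(a)}$ for the list of eigenvalues without $\xi_a$, define

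$$g=\sum_{a=1}^n\ \sum_{j+l\le J}\chi_{s+j}(\xi_a)\,f_j(\xi^{(a)})\,r_l(\xi^{(a)}).$$

(a) Both terms vanish unless $S$ is a set of distinct edges. Let $R_\alpha$ be the coefficient of $\xi^\alpha$ in $a_Mp-Qg$, where $\alpha$ is a partition of $m$.

Suppose first that $j=m-\alpha_1\le J$. Since $u^L$ divides $\chi_i$, only $a=1$ contributes. Up to degree $J$ in $\xi^{(1)}$, the factors $r_l$ cancel the factor $\prod_{i\ge2}(1-\xi_i)^{-1/2}$ of $Q$. By (5.6),

$$R_\alpha=[\xi^\alpha]p\cdot[u^M](1-u)^{L-1/2}P_{s+j}(u).$$

For $N\ge M/2$, the coefficient of $u^N$ in $(1-u)^{L-1/2}$ has modulus at most $\binom NL^{-1}\le(2L/M)^L$. Thus $|R_\alpha|\le e^{h(\alpha)/3}(CJ/M)^J$.

Suppose next that $m-\alpha_1>J$. Since $\alpha_i\le M/2$ for $i\ge2$,

$$h(\alpha)\ge\sum_{i\ge2}\min(\alpha_i,J)\log(M/J)\ge J\log(M/J).$$

We claim that $|R_\alpha|\le C^Je^{h(\alpha)/3}$. The coefficients of $Q$ and of $r_l$ have modulus at most 1, and there are $e^{o(J)}$ monomials of degree at most $M$. So it suffices to bound the coefficient of $\xi^\beta$ in $f_j(\xi^{(a)})$ when $\beta\le\alpha$ coordinatewise, $|\beta|\le J$, $\beta_a=0$ and $\alpha_a>J$.

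By (5.5) at the point $((\beta_i/M)^{1/3})_i$, this coefficient is at most $e^{J+h(\beta)/3}$. After exchanging coordinates 1 and $a$ of $\beta$, we have $\beta_1=0$ and $\beta_i\le\min(\alpha_i,J)$ for $i\ge2$. Hence $h(\beta)\le h(\alpha)$ term by term, which proves the claim.

In both cases

$$|R_\alpha|e^{-2h(\alpha)/5}\le C^J(J/M)^{J/15}\le e^{-2J}.$$

Now (a) follows from Proposition 2.1.

(b) Cauchy's estimate on the circle of radius $\rho$, with (5.5), gives

$$|f_j(\xi^{(1)})r_l(\xi^{(1)})|\le\rho^{-j-l}e^{o(J)}.$$

The function to be approximated is $\sum_{j,l}\xi_1^{-s-j}f_j(\xi^{(1)})r_l(\xi^{(1)})$. Its terms with $j+l>J$ total at most $(C/\rho)^J$. By (5.6),

$$|\chi_i(\xi_1)-\xi_1^{-i}|\le(12C_0\varepsilon)^J,$$

and we fix $\varepsilon\le0.01$ so that this is at most $e^{-2J}$.

For $a\ge2$ we have $|\chi_i(\xi_a)|\le(Cn^{-0.002})^J$ and $\|\xi^{(a)}\|_3\le2$. Cauchy's estimate with radius $\frac12(J/M)^{1/3}$ gives $|f_j(\xi^{(a)})|\le(CM/J)^{J/3}$, and with radius $1/4$ it gives $|r_l(\xi^{(a)})|\le C^J$. Since $(M/J)^{1/3}\le n^{0.0017}$, these terms are $O(e^{-2J})$.

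(c) Use Cauchy's estimate with radius $n^{-2}$. □

We return to the proposition. Expanding each $b_k$ into monomials writes $F$ as a sum of terms $\pm x^Sp$. Since $b_k$ has at most $k^2n^{k-1}$ terms, the sum of $(C/n)^{\deg x^S}$ over this expansion is $e^{O(n)}$ for every constant $C$.

Let $\tilde G$ be obtained by replacing each $p$ by its polynomial $g$. By Lemma A.2(a), (2.2) and (2.4),

$$\frac{a_M\ell(F)}{\ell(Q)}=\int\mathbb E\,\tilde G(X(d,Y))\,d\nu^n+O(e^{-J+O(n)}).$$

On the support, the entries of $X(d,Y)$ have modulus at most $16/n$, so $|\tilde G|\le n^{CJ}$ by Lemma A.2(c). Lemma A.1(a) and the bound on $|\nu^n|(\mathcal D^c)$ therefore allow us to restrict to $d\in\mathcal D$ and $Y\in\mathcal G$.

On that set, Lemmas A.1(b) and A.2(b) give $|\tilde G-G|\le e^{-J+O(n)}$. Cauchy's estimate and (5.3) give $|G-G_J|\le\rho^{-J}e^{o(J)}$. They also give $|G_J|\le n^{CJ}$ for every value of $Y$, so the restriction to $\mathcal G$ can be removed again. □

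**Proof of Proposition 2.3.** We first write $\Phi$ explicitly. Put $w_a=d_a/\bar d$, so that $\sum_a w_a=n$. The matrix $X(d,Y)/\bar d$ has the same eigenvalues as $\Pi+V$, where $\Pi=w\mathbf 1^{\mathsf T}/n$ and $V=\operatorname{diag}(w)Y/n$. Set

$$s_j=\operatorname{tr}\Pi V^j,\qquad\tau_j=\operatorname{tr}V^j,\qquad\zeta=\xi_1/\bar d,\qquad\pi_k=\sum_{i\ge2}(\xi_i/\bar d)^k .$$

We have $\det(u-\Pi-V)=\det(u-V)\big(1-\sum_{j\ge0}s_ju^{-j-1}\big)$, with $s_0=1$. This identity and the argument principle give

$$\zeta=1+\sum_{j\ge1}s_j\zeta^{-j}, \tag{5.7}$$

$$\pi_k=\tau_k-\frac k{2\pi i}\oint_{|u|=1/2}u^{k-1}\log\Big(1+\frac1{1-u}\sum_{j\ge1}s_ju^{-j}\Big)du. \tag{5.8}$$

With $b_k$ evaluated at $X(d,Y)/\bar d$,

$$\Phi=\sum_km_k\log\big(1+(\pi_k-b_k)\zeta^{-k}\big)-\frac12\sum_{k\ge1}\frac{\bar d^{\,k}\pi_k}k. \tag{5.9}$$

Give $s_j$ weight $j$. By Lagrange inversion in (5.7) and by (5.8), both $\zeta^{-1}$ and $\pi_k-\tau_k$ are power series in the $s_j$ whose coefficients of weight $l$ have moduli summing to at most $C^l$. In $\pi_k-\tau_k$ only weights $l\ge k$ occur.

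In the resulting expansion of (5.9), replace $w_a$ and $\bar d$ by 10, replace each numerical coefficient by its modulus, and delete the constant term. This gives a series $\Phi^+=\sum_\gamma A^+_\gamma y^\gamma$ that dominates $\Phi-\Phi(0)=\sum_\gamma A_\gamma y^\gamma$ coefficientwise and is invariant under permutations of the vertices.

After this replacement, $|s_j|\le(C\|Y\|_3/n)^j$, and the same bound holds for $\tau_j$ when $j\ge3$. If $\mathcal N(Y)\le cn^2$, then also $|\tau_1|,|\tau_2|\le n$ and $|b_k|\le C\mathcal N(Y)/n^2$. Since $m_1=m_2=0$, it follows that $\Phi^+$ is analytic in this region, with

$$|\Phi^+(Y)|\le C\mathcal N(Y). \tag{5.10}$$

A *configuration* $\Gamma$ is a finite multiset of nonconstant monomials in the entries of $Y$. Write $y^\Gamma$ for their product and $|\Gamma|$ for its degree, called the size of $\Gamma$. Put $A(\Gamma)=\prod_\gamma A_\gamma^{j_\gamma}/j_\gamma!$, where $j_\gamma$ are the multiplicities, and define $A^+(\Gamma)$ likewise.

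We identify off-diagonal variables with edges. Call $\Gamma$ *closed* if no edge has exponent exactly 1 in $y^\Gamma$. A *polymer* is a closed configuration that contains an edge and whose members are connected under the relation of sharing an edge. Let $W_k$ be the sum of $A^+(\Gamma)$ over polymers of size $k$. By symmetry, the polymers containing a given edge carry at most a fraction $k/M$ of this sum.

**Lemma A.3.** *For $k\le J$ we have $W_k\le J(2/\rho)^k$.*

**Proof.** Let $Y'$ be symmetric with diagonal entries 1 and independent entries above the diagonal, equal to $2$ or $-1$ with probabilities $1/3$ and $2/3$. These entries are centred, and their higher moments are at least 1. For $l\le J$, the total $A^+$-weight of all closed configurations of size $l$ is therefore at most

$$\mathbb E\,[t^l]\exp\Phi^+(tY')\le\rho^{-l}e^{o(J)}. \tag{5.11}$$

Here we used (5.3), (5.10), Lemma A.1(a), and Cauchy's estimate with radius $\rho$ on $\mathcal G$ and radius $1/n$ off $\mathcal G$.

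Put $L=\lfloor J/k\rfloor$ and draw $L$ polymers of size $k$ independently, with probabilities proportional to $A^+$. Mark a member of one of them if it shares an edge with another of the $L$ polymers. The expected number of marked members is at most $J^2/M$. So at least half of the total weight $W_k^L$ comes from tuples with at most $b=2J^2/M$ marked members.

The union of such a tuple is a closed configuration $\Gamma$ of size $Lk$. The weight of the tuples with union $\Gamma$ is $A^+(\Gamma)$ times the number of admissible ways to assign the members of $\Gamma$, regarded as distinguishable, to the $L$ polymers.

There are at most $(J^2+1)^b=e^{o(J)}$ ways to choose and assign the marked members. An unmarked member shares edges only within its own polymer. By connectedness, these choices therefore determine every polymer that has a marked member. The other polymers are components of $\Gamma$, and can be assigned in at most $L!$ ways. By (5.11),

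$$W_k^L\le L!\,\rho^{-Lk}e^{o(J)}.$$

Since $Lk\ge J/2$, taking $L$-th roots proves the lemma. □

Give a polymer of size at most $J$ the activity $a(\Gamma)=A(\Gamma)\,t^{|\Gamma|}\,\mathbb Ey^\Gamma$. For an edge set $E$, let $\Xi_E(t)$ be the sum of $\prod a(\Gamma)$ over families of pairwise edge-disjoint such polymers with edges in $E$. By (2.3), $|\mathbb Ey^\Gamma|\le2^{|\Gamma|}$. For $|t|\le\rho/16$ and any edge $e$, Lemma A.3 gives

$$\sum_{\Gamma\ni e}2^{|\Gamma|}|a(\Gamma)|\le\frac JM\sum_{k\ge1}k2^{-k}=\frac{2J}M .$$

For $e\in E$ we have the recursion

$$\Xi_E=\Xi_{E\setminus e}+\sum_{\Gamma\ni e}a(\Gamma)\,\Xi_{E\setminus\Gamma},$$

where the sum is over polymers with edges in $E$. Induction on $|E|$ shows that $\Xi_E\ne0$ and $|\Xi_E/\Xi_{E\setminus e}-1|\le2J/M$, since the induction hypothesis gives $|\Xi_{E\setminus\Gamma}/\Xi_{E\setminus e}|\le2^{|\Gamma|}$. Consequently

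$$\Psi(t)=\Phi(-tI)+\log\Xi_{E(K_n)}(t)$$

is analytic and $O(J)$ for $|t|\le\rho/16$.

By independence, $e^{\Psi(t)}$ and $\mathbb Ee^{\Phi(tY)}$ have the same Taylor coefficients up to order $J$. The term $\Phi(-tI)$ accounts for the monomials that contain no edge. Since $\rho^{k_0}=n^2$, Cauchy's estimate yields

$$\mathbb EG_J=e^{\Psi(1)}+O((C/\rho)^J),\qquad\Psi(1)=\sum_{k\le k_0}[t^k]\Psi+o(1).$$

The last sum differs from $\sum_{r\le k_0}\kappa_r(\Phi^*)/r!$ by joint cumulants of configurations with at least two members and size between $k_0+1$ and $k_0^2$. These cumulants are bounded, and they vanish unless the configuration is a polymer. By Lemma A.3 the difference is $o(1)$. □

**Proof of Theorems 3.1 and 3.2.** It remains to evaluate finitely many cumulants and integrate over $d$. Since $\mathbb E[(1+y_{ab})^2f]=0$ for every polynomial $f$, cumulants are unchanged by the reductions

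$$y_{aa}\to-1,\qquad y_{ab}^2\to-1-2y_{ab}. \tag{5.12}$$

For a simple graph $H$ with $v(H)$ vertices, none isolated, a *density* is a sum

$$t_H=n^{-v(H)}\sum_{\phi\text{ injective}}\ \prod_{a\in V(H)}w_{\phi(a)}^{j_a}\prod_{ab\in E(H)}y_{\phi(a)\phi(b)}$$

with fixed exponents $j_a$. We write $t_1,t_2,t_3,t_\triangle,t_\square$ for the densities, with all $j_a=1$, of the paths with one, two and three edges, the triangle and the 4-cycle. Put

$$\Delta=\frac{n^2}6t_\triangle=\frac1n\sum_{a<b<c}w_aw_bw_c\,y_{ab}y_{bc}y_{ca}.$$

If $H$ has maximum degree at most 2, let $\operatorname{ord}H$ be the number of its triangle components plus half the number of its other vertices. Otherwise let $\operatorname{ord}H=v(H)/3$. Thus $\operatorname{ord}H\ge1$, with equality only for the edge and the triangle.

The joint cumulant of $t_{H_1},\dots,t_{H_r}$ and $q$ copies of $\Delta$ is a sum over *patterns*, that is, ways of overlaying $H_1,\dots,H_r$ and $q$ triangles. A pattern contributes only if every edge is covered at least twice and the $r+q$ pieces are connected through shared edges. If it has $v$ vertices, it contributes $O(n^{-D})$, where

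$$D=\sum_iv(H_i)+q-v .$$

**Lemma A.4.** *Consider a contributing pattern.*

*(a) If $r=0$, then $D\ge0$, except for a doubled triangle, where $D=-1$. The patterns with $D=0$ are a tripled triangle, the four faces of a tetrahedron, and two doubled triangles sharing an edge.*

*(b) If $r\ge1$, then $D\ge\sum_i\operatorname{ord}H_i$.*

*(c) If each $H_i$ is an edge, a three-edge path or a 4-cycle, then equality in (b) holds only for two coinciding copies with $q=0$, an edge with a doubled triangle on it, and a 4-cycle with the two triangles on one of its chords.*

**Proof.** Call a vertex *weak* if it lies in no $H_i$ and in exactly two of the $q$ triangles. These two triangles must coincide. Unless the whole pattern is a doubled triangle, connectedness allows each triangle at most one weak vertex.

Let a triangle give $1/2$ to its weak vertex and $1/4$ to each other vertex, or $1/3$ to each vertex if none is weak. Let each $H_i$ give 1 to each of its vertices, and subtract 1 at every vertex. The resulting charges sum to $D$.

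Consider a vertex outside all the $H_i$. It lies in at least two triangles. If it lies in exactly three, none of them has a weak vertex, since otherwise two would coincide and the third would leave an edge covered once. So its charge is nonnegative.

(a) This proves $D\ge0$. Equality requires every vertex to be weak, or to lie in three triangles, or to lie in four triangles that all have weak vertices. If there is a weak vertex, its doubled triangle is attached to the rest along the opposite edge, and this forces two doubled triangles on that edge. Otherwise the link of every vertex is a triple edge or a triangle, which gives the other two patterns.

(b) A vertex lying in $j\ge2$ of the graphs $H_i$ has charge at least $j-1\ge j/2$. A vertex lying in one $H_i$ and at least two triangles has charge at least $1/2$. Any remaining vertex of $H_i$ has degree two and lies only in the triangle spanned by its two edges. Call it an *ear*. Its charge is $1/3$.

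This proves (b) unless some ear lies in a nontriangular component of an $H_i$ of maximum degree at most 2. In that case delete the ear and its triangle, and join its two neighbours in $H_i$. The new pattern is still connected and covers each edge at least twice. The value of $D$ drops by 1, while $\operatorname{ord}H_i$ drops by 1 if the component was a 4-cycle and by $1/2$ otherwise. Induction proves (b).

(c) Under equality, an ear can lie only in a 4-cycle. Remove it as above and count the resulting triangle among the $q$ triangles. In total this lowers $D$ by 3 and $\sum\operatorname{ord}H_i$ by 2. By (a) and (b), what remains must be a doubled triangle. This gives the third pattern.

Suppose there are no ears. Then each vertex of an $H_i$ lies either in exactly two of the graphs and no triangle, or in one graph and one doubled triangle with a weak vertex. If $q=0$, the two graphs at any vertex have the same edges there, so they coincide. If $q>0$, some triangle contains an edge of some $H_i$. Neither end of that edge can meet another edge of $H_i$, which gives the second pattern. □

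*Step 1: discarding small terms.* A *term* is a product $n^{-j}t_{H_1}\cdots t_{H_r}$ with a bounded coefficient. Its *order* is $j+\sum\operatorname{ord}H_i$. After the reductions (5.12), $\Phi^*/n^2$ is a sum of boundedly many terms.

A cumulant of products is a sum, over connected partitions of the factors, of products of cumulants (Leonov and Shiryaev (1959)). So by Lemma A.4(b), a joint cumulant of one or more terms and any fixed number of copies of $\Delta$ is $O(n^{-u})$, where $u$ is the sum of the orders of the terms.

Put

$$\delta_d=\frac1n\sum_a|d_a-1|,\qquad\sigma=\sum_a(w_a-1)^2 .$$

Then $n^{-1}\sum w_a^2=1+\sigma/n$, and $n^{-1}\sum w_a^j=1+O(\delta_d)$ for each fixed $j$.

Write $\simeq$ for equality up to (5.12), terms of order greater than 2, and changes in terms of order 2 that vanish at $d=(1,\dots,1)$. We shall see that, apart from a multiple of $t_\triangle$, all nonconstant terms of $\Phi^*/n^2$ have order at least 2. Therefore replacing $\Phi^*/n^2$ by an equivalent expression changes each cumulant of $\Phi^*$ by $O(\delta_d)+o(1)$.

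*Step 2: expansion of $\Phi^*$.* Group the walks in $s_j$ or $\tau_j$ by their coincident vertices. If $i$ vertices are lost through coincidences, the group is $n^{-i}$ times a combination of densities, each containing every edge that the walk traverses exactly once. If there is no such edge, a constant may occur as well. Listing the coincidences for $j\le3$ gives

$$s_1\simeq t_1-\frac1n-\frac\sigma{n^2},\qquad s_2\simeq t_2-\frac{4t_1}n-\frac1n+\frac{2-\sigma}{n^2},\qquad s_3\simeq t_3+\frac{t_\triangle-2t_1}n+\frac5{n^2}.$$

In the last constant, 2 comes from the walk $abab$, and 1 comes from each of $aaba$, $abba$ and $abaa$.

For $s_j$ with $j\ge4$ and $\tau_j$ with $j\ge6$, the groups with $i\le1$ have order greater than 2. A group with $i=2$ has order 2 only if no edge is traversed exactly once. Counting vertices and edges, this leaves the two walks around a two-edge tree in $s_4$ and the five walks around a three-edge tree in $\tau_6$. With (5.8) we obtain

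$$s_4\simeq\frac2{n^2},\qquad s_j\simeq0\quad(j\ge5),\qquad\pi_6\simeq-\frac5{n^2},\qquad\pi_k\simeq0\quad(k\ge7).$$

Up to terms of positive order, $\pi_1=\pi_2=-1$ and $\pi_k=0$ for $k\ge3$. So the last sum in (5.9) contributes $3/4+O(\delta_d)$.

By (5.7), $\log\zeta\simeq\sum_js_j-\frac12\sum_{i,j}(1+i+j)s_is_j$. Writing $Z=(1+\frac1n)t_1+t_2+t_3-\frac32t_1^2$, this becomes

$$\log\zeta\simeq Z+\frac{t_\triangle}n-\frac2n+\frac{1-2\sigma}{n^2}. \tag{5.13}$$

For $k\le K$, the logarithm in (5.9) equals $\log c_k-k\log\zeta$, with $c_k$ evaluated at $X(d,Y)/\bar d$. Expand $c_k$ over the subgraphs of a $k$-cycle. Those of order at most 2 are the paths with at most three edges, the $k(k-3)/2$ pairs of disjoint edges, and the whole cycle when $k\le4$. The density of two disjoint edges is $\simeq t_1^2+2/n^2$. After division by the constant term of $c_k$, each density $t_H$ carries the factor $n^{v(H)}/(n)_{v(H)}$ at $d=(1,\dots,1)$. Hence

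$$\log c_k\simeq\log\frac{(n)_k}{n^k}-\binom k2\frac\sigma{n^2}+kZ+\frac{k(k-3)}{n^2}+R_k, \tag{5.14}$$

where

$$R_3=\Big(1+\frac3n\Big)t_\triangle-3t_3-3t_1t_\triangle-\frac12t_\triangle^2,\qquad R_4=t_\square,\qquad R_k=0\quad(k\ge5).$$

The expression $Z$ cancels between (5.13) and (5.14). Put $\omega=\theta_3+\dots+\theta_K$. We may thus replace $\Phi^*$ by $\Phi_0+\beta\Delta+\Phi_1$, where

$$\Phi_0=\frac34-\frac5{12}\theta_6\mathbf 1_{\{K=5\}}+\sum_{k\le K}m_k\Big(\log\frac{(n)_k}{n^k}+\frac{2k}n+\frac{k(k-4)}{n^2}+\frac{k(5-k)\sigma}{2n^2}\Big),$$

$$\beta=\theta_3+\frac{2\theta_3-3\omega}n,\qquad\Phi_1=-\theta_3n^2\Big(\frac{t_3}2+\frac{t_1t_\triangle}2+\frac{t_\triangle^2}{12}\Big)+\frac{\theta_4}8n^2t_\square .$$

*Step 3: the cumulants.* All values in this step hold up to $O(\delta_d)+o(1)$. By (2.3), $\mathbb Ey^2=-1$, $\mathbb Ey^3=2$ and $\mathbb Ey^4=-3$. The four patterns in Lemma A.4(a) therefore have joint cumulants $-1$, $8$, $1$ and $-4$, in the order listed there. Counting their placements gives

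$$\sum_{r\le k_0}\frac{\kappa_r(\beta\Delta)}{r!}=-\frac{\beta^2}{12}\Big(n\Big(1+\frac\sigma n\Big)^3-3\Big)+\frac29\theta_3^3+\Big(\frac1{24}-\frac14\Big)\theta_3^4 . \tag{5.15}$$

The remaining contributions are the cumulants of $\Phi_1$ under the law tilted by $e^{\beta\Delta}$. We regard tilted cumulants as formal power series in $\beta$ and evaluate them coefficientwise.

Since $nt_\triangle=6\Delta/n$, Lemma A.4(a,b) shows that $nt_\triangle$ has tilted mean $-\theta_3$ and that all other tilted cumulants involving it vanish in the limit. By Lemma A.4(c), the only nonvanishing tilted joint cumulants of the other three variables are these:

| Variable | First cumulant | Second cumulant |
|---|---|---|
| $nt_1$ | $\theta_3^2$ | $-2$ |
| $n^2t_3$ | $0$ | $-2$ |
| $n^2t_\square$ | $-2\theta_3^2$ | $8$ |

The first cumulants come from the last two patterns of Lemma A.4(c), and the second cumulant for a graph $H$ is $(-1)^{|E(H)|}|\operatorname{Aut}H|$.

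With $nt_\triangle$ replaced by $-\theta_3$, the polynomial $\Phi_1$ is linear in these three variables. Only its first two cumulants survive, and they have degree at most 4 in $\beta$, so the cutoff $r\le k_0$ has no effect. Their contribution is

$$\Big(\frac{\theta_3^4}2-\frac{\theta_3^3}{12}-\frac{\theta_3^2\theta_4}4\Big)+\frac12\Big(-\frac{\theta_3^2}2-\frac{\theta_3^4}2+\frac{\theta_4^2}8\Big). \tag{5.16}$$

Adding $\Phi_0$, (5.15) and (5.16), we find uniformly on $\mathcal D$ that

$$\sum_{r\le k_0}\frac{\kappa_r(\Phi^*)}{r!}=\Psi_0+O(|\sigma-2|+\delta_d)+o(1),$$

where

$$\Psi_0=\sum_{k\le K}m_k\log\frac{(n)_k}{n^k}+\omega\Big(n-\frac12\Big)-\frac{n\theta_3^2}{12}+\frac34-\frac5{12}\theta_6\mathbf 1_{\{K=5\}}+\frac{\omega\theta_3}2+\Lambda .$$

*Step 4: integration over $d$.* On $\mathcal D$ we have $|\sigma|\le C\sum_a|d_a-1|^2$. Standard tail bounds for $\chi_n^2$ give

$$\int e^{C(u-1)^2}d\nu_0(u)=1+O(1/n)$$

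for every fixed $C$. The corresponding integral of $e^{C|u-1|^2}$ against $|\nu_1|$ is $O(e^{-cn})$. So the part of $\nu^n$ involving at least one factor $\nu_1$ contributes $o(e^{\Psi_0})$.

The measure $\nu_0^n$ has mass $1-o(1)$. Since $n\operatorname{Var}(n/\chi_n^2)\to2$, the law of large numbers gives $\sigma\to2$ and $\delta_d\to0$ in measure. The exponential bound above supplies uniform integrability. As $\Psi_0=O(n)$, the additive errors in Propositions 2.2 and 2.3 are negligible, and (2.1) gives

$$D_K(\mu)=\frac{\sqrt{\pi M}\,((n-2)!!)^n}{z_\mu}\,e^{\Psi_0+o(1)}. \tag{5.17}$$

If no part exceeds $K$, then $\omega=1$, and Theorem 3.2 follows from (5.17) and (2.2). For Theorem 3.1 take $K=5$ and substitute

$$m_k\log\frac{(n)_k}{n^k}=-\theta_k\Big(\frac{(n-1)(k-1)}4+\frac{(k-1)(2k-1)}{24}\Big)+o(1),\qquad k=3,4,5.\quad\square$$

**Proof of Corollaries 4.1–4.3.** Corollary 4.1 follows from Theorem 3.2 and Stirling's formula for $(M/k)!$. Corollary 4.3 follows from Theorem 3.1 and (2.2). The first statement of Corollary 4.2 is a special case of Theorem 3.1.

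For the second statement, recall that under the Ewens distribution $m_1,\dots,m_6$ converge jointly to independent Poisson variables with means $1/(2k)$ (Arratia, Barbour and Tavaré (1992)). The conditioning event thus has probability tending to $e^{-3/4}$. The types with $m_3+\dots+m_6\le\sqrt n$ have conditional probability $1-o(1)$, and on these types the ratio of the two laws tends uniformly to 1. □
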